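\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\lam}{\lambda}
\newcommand{\eb}{\bar e}

\begin{document}

\title[A short proof of radial soliton resolution]{A short proof of soliton resolution for the radial energy-critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
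Jendrej and Lawrie showed that a radial solution of the focusing energy-critical wave equation in dimension $D\ge4$ which stays bounded in the energy space decomposes, continuously in time, into rescaled ground states and radiation. We give a short proof of this theorem, the same in every dimension. It rests on a Liouville theorem for non-radiative solutions, which we derive from a self-similar monotonicity formula. No modulation analysis, dispersive profile decomposition or channel of energy estimate is used, and resolution along a sequence of times is not assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}

Fix an integer $D\ge4$. The subject of this paper is the equation
\begin{equation}\label{eq:nlw}
u_{tt}-u_{rr}-\frac{D-1}{r}u_r=|u|^{\frac4{D-2}}u
\end{equation}
for a real-valued radial function $u=u(t,r)$, where $r=|x|$ and $x\in\R^D$. Put
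\[
k:=\frac{D-2}2\ge1,\qquad p:=\frac{2D}{D-2}=2+\frac2k .
\]
Pairs are written in boldface, $\bs u=(u,\dot u)$, and $\bs u(t)=(u(t),u_t(t))$ for a function of time. The energy space $\E$ consists of the radial pairs in $\dot H^1\times L^2(\R^D)$. Its norm and the conserved energy are
\[
\|\bs u\|_\E^2:=\int_0^\infty(\dot u^2+u_r^2)\,r^{D-1}\ud r,\qquad
E(\bs u):=\frac12\|\bs u\|_\E^2-\frac1p\|u\|_{L^p}^p ,
\]
where $L^p$ refers to the measure $r^{D-1}\ud r$. By Hardy's inequality, adding $u^2/r^2$ to the first integrand gives an equivalent norm. The ground state and its rescalings,
\[
W(r):=\Big(1+\frac{r^2}{D(D-2)}\Big)^{-k},\qquad W_\lam(r):=\lam^{-k}W(r/\lam),\qquad \bs W_\lam:=(W_\lam,0),
\]
are stationary solutions of \eqref{eq:nlw}. A \emph{free wave} is a solution in $C(\R;\E)$ of the linear wave equation.

\subsection{Statement of the results}

We prove the main theorem of \cite{JL}.

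\begin{mainthm}[Soliton resolution]\label{thm:main}
Let $D\ge4$. Let $\bs u$ be the solution of \eqref{eq:nlw} with data $\bs u(0)\in\E$, let $[0,T_+)$ be its maximal forward lifespan, and assume that
\[
\limsup_{t\to T_+}\|\bs u(t)\|_\E<\infty .
\]
Set $\ell(t):=t$ if $T_+=\infty$, and $\ell(t):=T_+-t$ if $T_+<\infty$. Then there are $T_0\in(0,T_+)$, an integer $N\ge0$, signs $\iota_1,\dots,\iota_N\in\{-1,1\}$, continuous functions $\lam_1,\dots,\lam_N:[T_0,T_+)\to(0,\infty)$ and a radiation term $\bs u^*(t)\in\E$ such that, with $\lam_{N+1}:=\ell$,
\begin{equation}\label{eq:main}
\lim_{t\to T_+}\bigg(\Big\|\bs u(t)-\bs u^*(t)-\sum_{j=1}^N\iota_j\bs W_{\lam_j(t)}\Big\|_\E+\sum_{j=1}^N\frac{\lam_j(t)}{\lam_{j+1}(t)}\bigg)=0 .
\end{equation}

\emph{(Global solution)} If $T_+=\infty$, then $\bs u^*$ is a free wave.

\emph{(Blow-up solution)} If $T_+<\infty$, then $\bs u^*(t)=\bs u_0^*$ does not depend on $t$, and $N\ge1$.
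\end{mainthm}

The statement for negative times follows by time reversal. We deduce Theorem~\ref{thm:main} from a Liouville theorem. Since it will be applied to weak limits, we state it for solutions on which nothing is imposed at $r=0$.

\begin{defn}\label{def:off}
An \emph{off-axis solution} on an interval $I$ is a distributional solution of \eqref{eq:nlw} in the interior of $I\times(0,\infty)$ such that $\bs u\in C(I;H^1_{\rm loc}\times L^2_{\rm loc}(0,\infty))$ and $\bs u(t)$ is bounded in $\E$ for $t\in I$. It is \emph{non-radiative} if $I=\R$ and
\begin{equation}\label{eq:nonrad}
\lim_{t\to\pm\infty}\int_{|t|-L}^{|t|+L}(u_t^2+u_r^2)\,r^{D-1}\ud r=0\qquad\text{for every }L>0 .
\end{equation}
\end{defn}

\begin{mainthm}[Rigidity]\label{thm:rigid}
Let $D\ge4$. The only non-radiative off-axis solutions of \eqref{eq:nlw} are $0$ and $\pm W_\lam$, $\lam>0$.
\end{mainthm}

The second result stated in the introduction of \cite{JL} is also a consequence.

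\begin{prop}[No elastic collisions]\label{prop:inelastic}
A solution of \eqref{eq:nlw} for which \eqref{eq:main} holds with $\bs u^*=0$ in both time directions is stationary.
\end{prop}

\begin{rem}
Soliton resolution for \eqref{eq:nlw} was first established by Duyckaerts, Kenig and Merle, for $D=3$ in \cite{DKM13} and for all odd $D$ in \cite{DKM23}. The cases $D=4$ and $D=6$ are due to Duyckaerts, Kenig, Martel and Merle \cite{DKMM} and to Collot, Duyckaerts, Kenig and Merle \cite{CDKM}. These works use channels of energy. The idea of reducing the resolution to the rigidity of non-radiative solutions comes from them, and they contain versions of Theorem~\ref{thm:rigid} in the dimensions they treat.

The proof of Jendrej and Lawrie \cite{JL} covers all $D\ge4$. It first obtains the resolution along one sequence of times, building on \cite{CKLS,JK,Rod}. It then excludes repeated collisions by a no-return argument. That argument requires refined modulation equations for all the colliding bubbles, with separate treatments of $D=4$, $D=5$ and $D\ge6$.
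\end{rem}

\begin{rem}
Several tools used below are borrowed. The passage to an equation of wave map type, and its integration along characteristics, follow \cite{CTZ,STZ,CKLS,JK}. The multiplier in Lemma~\ref{lem:mono} is a truncation of the one behind the self-similar Lyapunov functional of \cite{AM,KM}; see \cite{ST} for its use with wave maps. That linear non-radiative waves are polynomial in time is known from \cite{KLLS,DKMM,CDKM2}, and we reprove the form we need. The extraction of bubbles in Lemma~\ref{lem:bubbles} is the usual concentration-compactness procedure, as in \cite{Ge}. Removing the remainder by a virial identity is an idea of Jia and Kenig \cite{JK}.

We also mention that Chen, Holmer and Shen \cite{CHS} recently decomposed bounded global solutions in $D=3$, without symmetry, along a subsequence of any prescribed sequence of times. They too use information from both sides of the given time. What we believe to be new here is the proof of Theorem~\ref{thm:rigid} and the resulting direct route to Theorem~\ref{thm:main}.
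\end{rem}

\subsection{Summary of the proof}

Only two results are quoted: the local Cauchy theory, and the existence of a free wave with a prescribed radiation field.

\textbf{Step 1: Limits do not radiate.} The function $v=r^{(D-1)/2}u$ solves a one-dimensional wave equation with a source of size $O(r^{-3/2})$. Therefore $v_t\mp v_r$ equals a fixed $L^2$ function of $t\mp r$, up to an error $O(r^{-1/2})$. A fixed $L^2$ function disappears when we zoom in at times $t_n\to T_+$. So every limit of rescalings of $u$, along \emph{any} sequence of times, is non-radiative.

\textbf{Step 2: Rigidity.} Given a non-radiative solution, we apply the self-similar monotonicity formula in the forward cone with vertex at time $-R$ and in the backward cone with vertex at time $R$, and add the results at $t=0$. The momentum terms cancel, and we obtain
\begin{equation}\label{eq:intro}
\cD(R)+X(R)\lesssim R^{-2}Y(R).
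\end{equation}
Here $\cD(R)$ is the dissipation, $X(R)$ is the energy at $t=0$ in $\{r>R\}$, and $Y(R)$ is the second moment of the energy at $t=0$ in $\{r<R\}$.

The errors caused by truncating the cones lie in the region where the solution is small. There it is close to a linear non-radiative wave. For $D\ge4$, a nonzero wave of this kind is not square integrable near the axis, while the dissipation controls exactly such a square integral. This lets us absorb the errors. It also shows that the energy in $\{R<r<2R\}$ is negligible compared with the left side of \eqref{eq:intro}. Hence $Y$ grows more slowly than $R$, and $R\,\cD(R)\to0$. But $\liminf R\,\cD(R)$ bounds the space-time integral of $u_t^2$.

\textbf{Step 3: Resolution.} By Steps 1 and 2, along any sequence of times $u-u^*$ is a sum of bubbles up to a remainder that is small in $L^p$. The number of bubbles is constant by continuity. Conservation of energy then shows that the energy norm of the remainder has a limit, and one virial identity shows that the limit is zero.

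\subsection{Notational conventions}

To a function $u$ we always associate
\[
\psi:=r^ku,\qquad v:=r^{1/2}\psi=r^{\frac{D-1}2}u ,
\]
and likewise for $\dot u$ and for functions carrying an index. We write $\nabla=(\p_t,\p_r)$ and $Q:=r^kW$. We use the density
\[
\eb:=r\dot\psi^2+r\psi_r^2+k^2\frac{\psi^2}r\simeq(\dot v-v_r)^2+(\dot v+v_r)^2+\frac{v^2}{r^2},
\qquad \|\bs u\|_{\E(r_1,r_2)}^2:=\int_{r_1}^{r_2}\eb\ud r .
\]
An integration by parts gives $\|\bs u\|_{\E(0,\infty)}=\|\bs u\|_\E$. The one-dimensional Sobolev inequality reads
\begin{equation}\label{eq:sob}
\psi(r)^2\lesssim\|\bs u\|_{\E(r,2r)}^2 .
\end{equation}
Constants may depend on $D$ and on the solution under study, but never on times or scales. The notation $a_n\ll b_n$ means $a_n/b_n\to0$.

\section{Preliminaries}

\subsection{Local Cauchy theory and free waves}

\begin{lem}[{\cite{KM,BCLPZ}}]\label{lem:cauchy}
For every $\bs u(0)\in\E$, equation \eqref{eq:nlw} has a unique maximal solution $\bs u\in C((T_-,T_+);\E)$ with locally finite Strichartz norms, and $E(\bs u(t))$ is constant. The time of existence is bounded below on compact subsets of $\E$. In particular, if $T_+<\infty$, then $\bs u(t)$ has no limit in $\E$ as $t\to T_+$.
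\end{lem}

The next statement is the radial case of a result of Friedlander \cite{Fr}, in the form given in \cite[Theorem 2.1]{DKM19}, which holds for all $D\ge3$.

\begin{lem}\label{lem:free}
For every $G\in L^2(\R)$ there is a free wave $u$ such that
\[
\lim_{t\to\infty}\int_0^\infty\Big(|v_t-v_r-G(t-r)|^2+|v_t+v_r|^2+\frac{v^2}{r^2}\Big)\ud r=0 .
\]
\end{lem}

\subsection{Virial identities}

Let $F(x):=\frac{k^2}2x^2-\frac1p|x|^p$. For $r>0$, equation \eqref{eq:nlw} is equivalent to each of
\begin{gather}
\psi_{tt}-\psi_{rr}-\frac1r\psi_r+\frac{F'(\psi)}{r^2}=0,\label{eq:psi}\\
v_{tt}-v_{rr}=-f,\qquad f:=\frac{Vv}{r^2},\qquad V:=k^2-\frac14-|\psi|^{p-2}.\label{eq:v}
\end{gather}
For an off-axis solution, \eqref{eq:sob} shows that $\psi$ and $V$ are bounded, and so $|f|\lesssim r^{-3/2}$. Moreover, for $r,r'$ in a compact set $K\subset(0,\infty)$,
\begin{equation}\label{eq:holder}
|\psi(t,r)-\psi(t',r')|\le C_K\big(|t-t'|+|r-r'|\big)^{1/2},
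\end{equation}
where $C_K$ depends only on $K$ and $\sup_t\|\bs u(t)\|_\E$. In the variable $r$ this follows from the bound on $\psi_r$. In the variable $t$, average over an $r$-interval of length $|t-t'|$ and use the bound on $\psi_t$.

Define
\[
e:=\frac r2(\psi_t^2+\psi_r^2)+\frac{F(\psi)}r,\qquad m:=r\psi_t\psi_r,\qquad \sigma:=\frac r2(\psi_t^2+\psi_r^2)-\frac{F(\psi)}r .
\]
All three are $O(\eb)$, and $E(\bs u)=\int_0^\infty e\ud r$.

\begin{lem}\label{lem:virial}
An off-axis solution satisfies, in the sense of distributions in $\{r>0\}$,
\begin{align}
\p_te&=\p_rm,\label{eq:en}\\
\p_t(rm)&=\p_r(r\sigma)-r\psi_t^2,\label{eq:mom}\\
\p_t(r\psi\psi_t)&=\p_r(r\psi\psi_r)+r\psi_t^2-r\psi_r^2-\psi F'(\psi)/r.\label{eq:lag}
\end{align}
\end{lem}

\begin{proof}
Multiply \eqref{eq:psi} by $r\psi_t$, $r^2\psi_r$ and $r\psi$. Since $\psi\in H^1_{\rm loc}$ and $\psi_{tt}-\psi_{rr}\in L^2_{\rm loc}$, the computation is justified by mollification.
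\end{proof}

\begin{rem}\label{rem:flux}
When such an identity is integrated over $[t_1,t_2]\times(0,\infty)$, a term $\p_rJ$ with $|J|\lesssim\min(r,1)\,\eb$ contributes nothing. Indeed, cutting off at $r\simeq\epsilon$ and $r\simeq1/\epsilon$ produces errors bounded by $\int_{t_1}^{t_2}\int_\epsilon^{2\epsilon}\eb\ud r\ud t$ and $\epsilon\int_{t_1}^{t_2}\int_0^\infty\eb\ud r\ud t$, and both tend to $0$. This is why no condition on the axis is needed.
\end{rem}

\begin{lem}\label{lem:static}
A time-independent off-axis solution is $0$ or $\pm W_\lam$ for some $\lam>0$.
\end{lem}

\begin{proof}
In the variable $s=\log r$ we have $\psi\in H^1(\R)$ and $\psi_{ss}=F'(\psi)$, hence $\psi_s^2=2F(\psi)$. If $\psi\not\equiv0$, then at a maximum point of $|\psi|$ we have $\psi_s=0$, and $|\psi|$ equals the unique positive zero of $F$. This applies to $Q$ too. By uniqueness for the ODE, $\psi$ is a translate of $\pm Q(e^s)$.
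\end{proof}

\subsection{Integration along characteristics}

For a function $h$ on $\R\times(0,\infty)$ let
\[
\K_\pm h(t,r):=\pm\int_0^\infty h(t\pm s,r+s)\ud s,\qquad\text{so that}\qquad(\p_t\pm\p_r)\K_\pm h=-h .
\]
Given an off-axis solution on $I$, we extend $f$ by zero for $t\notin I$. By dominated convergence, $\K_\pm f$ is continuous on $\R\times(0,\infty)$, and $|\K_\pm f|\lesssim r^{-1/2}$.

\begin{lem}\label{lem:char}
Let $u$ be an off-axis solution on $I$. There are $G_\pm\in L^2(\R)$ such that, for all $t\in I$ and almost all $r>0$,
\begin{equation}\label{eq:char}
(v_t\mp v_r)(t,r)=G_\pm(t\mp r)+\K_\pm f(t,r).
\end{equation}
With $T=\sup I$, the function $G_+$ vanishes on $(T,\infty)$, and
\begin{equation}\label{eq:G}
G_+=\lim_{t\to T}(v_t-v_r)(t,t-\cdot)\quad\text{in }L^2_{\rm loc}(-\infty,T).
\end{equation}
The symmetric statement holds for $G_-$ at $\inf I$.
\end{lem}

\begin{proof}
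By \eqref{eq:v}, the function $v_t\mp v_r-\K_\pm f$ is annihilated by $\p_t\pm\p_r$. So it is a function $G_\pm$ of $t\mp r$, which we extend by zero. We have $|\K_+f(t,r)|\lesssim\min(r^{-1/2},(T-t)r^{-3/2})$, and this gives \eqref{eq:G}. Since $(v_t-v_r)(t)$ is bounded in $L^2(0,\infty)$, it follows that $G_+\in L^2(\R)$. The argument for $G_-$ is the same.
\end{proof}

\begin{rem}\label{rem:equiv}
If $I=\R$, the following are equivalent: (a) $u$ is non-radiative; (b) $G_+=G_-=0$; (c) $v\in C^1$ and $|\nabla v|\lesssim r^{-1/2}$. Indeed, (a) implies (b) by \eqref{eq:G} and the bound $v^2/r^2\lesssim1/r$. Next, (b) implies (c) by \eqref{eq:char}. Finally, (c) gives $r^{D-1}|\nabla u|^2\lesssim1/r$, which implies (a).
\end{rem}

\section{Rigidity of non-radiative solutions}\label{sec:rigid}

In this section $u$ is a non-radiative off-axis solution. By Remark~\ref{rem:equiv}, $\psi\in C^1$ and
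\begin{equation}\label{eq:NR}
v_t\mp v_r=\K_\pm\big(Vv/r^2\big),\qquad |\psi|+r|\nabla\psi|\lesssim1 .
\end{equation}
We measure the data at $t=0$ by
\[
X(R):=\int_R^\infty\eb(0,r)\ud r,\quad Y(R):=\int_0^Rr^2\,\eb(0,r)\ud r,\quad A(R)^2:=\int_R^\infty\Big(\frac Rr\Big)^{\frac12}\eb(0,r)\ud r .
\]
Then $X(R)\to0$ as $R\to\infty$, and summing a geometric series gives
\begin{equation}\label{eq:sumA}
A(R)^2\le X(R),\qquad\sum_{j\ge0}A(2^jR)^2\le4X(R).
\end{equation}

\subsection{The solution at large scales}

\begin{lem}\label{lem:ext}
There is $R_0>0$ such that, for $R\ge R_0$ and $r\ge R+|t|$,
\[
e(t,r)\ge\tfrac14\eb(t,r),\qquad\|\bs u(t)\|_{\E(r,\infty)}^2\le2X(R),\qquad|\psi(t,r)|\lesssim A(R)(r/R)^{1/4}.
\]
\end{lem}

\begin{proof}
Fix $\epsilon_0>0$ such that $F(x)\ge k^2x^2/4$ for $|x|\le\epsilon_0$. Where $|\psi|\le\epsilon_0$ we have $\eb/4\le e\le\eb/2$ and $|m|\le e$. Integrating \eqref{eq:en} over a trapezoid with null sides on which $|\psi|\le\epsilon_0$ therefore gives
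\begin{equation}\label{eq:trap}
\int_{r_1}^{r_2}\eb(t,r)\ud r\le2\int_{r_1-|t|}^{r_2+|t|}\eb(0,r)\ud r .
\end{equation}
The function $h(t):=\sup_{r\ge R_0+|t|}|\psi(t,r)|$ is continuous by \eqref{eq:NR}, and $h(0)^2\lesssim X(R_0)$. If $h\le\epsilon_0$ between $0$ and $t$, then \eqref{eq:trap} and \eqref{eq:sob} give $h(t)^2\lesssim X(R_0)$. For $R_0$ large, a continuity argument shows that $h\le\epsilon_0$ on $\R$. So \eqref{eq:trap} holds whenever $r_1\ge R_0+|t|$, and the first two claims follow. For the third,
\[
\psi(t,r)^2\lesssim\|\bs u(t)\|_{\E(r,2r)}^2\le2\|\bs u(0)\|_{\E(R,3r)}^2\le2(3r/R)^{1/2}A(R)^2.\qedhere
\]
\end{proof}

The absence of radiation carries this bound into the light cone. Let $\psi_R(t,r):=\psi(Rt,Rr)$, and for $\delta\in(0,1)$ let
\[
\Gamma_\delta:=\{(t,r):\ r\ge\delta,\ r\ge|t|-1/\delta\}.
\]
Every compact subset of $\R\times(0,\infty)$ lies in some $\Gamma_\delta$. The rays defining $\K_\pm$ stay in $\Gamma_\delta$ if they start there.

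\begin{lem}\label{lem:inward}
For $R\ge R_0$ we have $|\psi_R|+r|\nabla\psi_R|\le C_\delta A(R)\,r^{1/4}$ on $\Gamma_\delta$.
\end{lem}

\begin{proof}
The function $v_R=r^{1/2}\psi_R$ satisfies the identities in \eqref{eq:NR} with the potential $V(Rt,Rr)$. For $a\le1$ put
\[
\Omega_a:=\{r\ge\delta,\ r\ge|t|+a\},\qquad h(a):=\sup_{\Omega_a}r^{-3/4}|v_R| .
\]
The function $h$ is nonincreasing, and it is finite because $\psi$ is bounded. Lemma~\ref{lem:ext} gives $h(1)\lesssim A(R)$. Rays starting in $\Omega_a$ stay in $\Omega_a$, so
\begin{equation}\label{eq:grad}
|\nabla v_R|\lesssim h(a)\int_r^\infty\rho^{-5/4}\ud\rho=4h(a)\,r^{-1/4}\quad\text{on }\Omega_a .
\end{equation}
If $(t,r)\in\Omega_a$ and $s\ge0$, then $(t,r+s)\in\Omega_{a+s}$. Integrating $\p_rv_R$ from $r$ to $r+1-a$ gives
\[
|v_R(t,r)|\le h(1)(r+1-a)^{3/4}+Cr^{-1/4}\int_a^1h(a')\ud a' .
\]
Divide by $r^{3/4}$. For $-1/\delta\le a\le1$ we get $h(a)\le C_\delta h(1)+C_\delta\int_a^1h$. Gronwall's inequality yields $h(-1/\delta)\le C_\delta A(R)$, and \eqref{eq:grad} bounds the gradient.
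\end{proof}

If $A(R)=0$ for some $R\ge R_0$, then $u=0$ by Lemma~\ref{lem:inward}. We assume from now on that $A(R)>0$ for all $R$. Let
\[
S_T:=(t-T)\p_t+r\p_r
\]
be the generator of dilations about the point $(T,0)$.

\begin{lem}\label{lem:blowdown}
Let $R_n\to\infty$. A subsequence of $\phi_n:=\psi_{R_n}/A(R_n)$ converges in $C^1_{\rm loc}(\R\times(0,\infty))$ to a solution of
\begin{equation}\label{eq:lin}
\phi_{tt}-\phi_{rr}-\frac1r\phi_r+\frac{k^2}{r^2}\phi=0
\end{equation}
with the following property. If $T\in\R$ and $\int_J\int_0^{1/2}(S_T\phi)^2\,r\ud r\ud t<\infty$ for some nonempty open interval $J$, then $S_T\phi\equiv0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:inward}, a subsequence of $\phi_n$ converges locally uniformly to some $\phi$. Since $A(R_n)\to0$, the bounded potentials $V(R_nt,R_nr)$ converge locally uniformly to $V_0:=k^2-\frac14$. The integrands in \eqref{eq:NR}, divided by $A(R_n)$, are bounded by $C_\delta r^{-5/4}$ on $\Gamma_\delta$. So the derivatives of $\phi_n$ converge locally uniformly too, and $z:=r^{1/2}\phi$ satisfies
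\begin{equation}\label{eq:z}
z_t\mp z_r=V_0\K_\pm(z/r^2),\qquad|z|+r|\nabla z|\le C_\delta r^{3/4}\ \text{ on }\Gamma_\delta .
\end{equation}
In particular \eqref{eq:lin} holds.

We claim that $\phi$ is a polynomial in $t$. Suppose that $\p_t^jz$ satisfies the identities in \eqref{eq:z} and is $O(r^{3/4-j})$ on each $\Gamma_\delta$. These identities show that $\nabla\p_t^jz$ is continuous and $O(r^{-1/4-j})$ on each $\Gamma_\delta$. We may then differentiate them in $t$ under the integral sign. By induction, the supposition holds for all $j$.

Fix $j\ge1$ so that $\nu:=j-\frac34$ satisfies $\nu(\nu+1)>V_0$, and let $c:=\sup_{\Gamma_\delta}r^\nu|\p_t^jz|<\infty$. The identities give $|\p_r\p_t^jz|\le\frac{V_0c}{\nu+1}r^{-\nu-1}$ on $\Gamma_\delta$. Integrating from $r$ to $\infty$, we find $c\le\frac{V_0}{\nu(\nu+1)}c$, so $c=0$. As $\delta$ is arbitrary, $\p_t^j\phi\equiv0$.

Now $\zeta:=S_T\phi$ also solves \eqref{eq:lin} and is a polynomial in $t$. For each fixed $t$ it is $O(r^{1/4})$ as $r\to\infty$. Suppose that $\zeta\not\equiv0$, and let $\zeta_*(r)\not\equiv0$ be its leading coefficient. Then $\zeta_*$ is a time-independent solution of \eqref{eq:lin}, so
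\[
\zeta_*=c_1r^k+c_2r^{-k}.
\]
The coefficients of a polynomial of given degree are controlled by finitely many of its values, and also by its $L^2(J)$ norm. The first fact gives $\zeta_*=O(r^{1/4})$ at infinity, so $c_1=0$. The second gives $\int_0^{1/2}\zeta_*^2\,r\ud r<\infty$, so $c_2=0$, because $k\ge1$. This is a contradiction.
\end{proof}

\subsection{The monotonicity formula}

Fix a smooth function $b$ on $[0,\infty)$ with $b(y)=(1-y^2)^{-1/2}$ for $y\le\frac12$ and $b(y)=0$ for $y\ge1$. For $t\ne T$ write $\tau:=|t-T|$ and $y:=r/\tau$, and define
\[
H_T(t):=\frac1{\tau^3}\int_0^{\tau/2}(S_T\psi)^2\,r\ud r,\qquad
B_T(t):=\frac1{\tau^2}\int_{\tau/2}^{\tau}|S_T\psi|\,|\nabla\psi|\,r\ud r .
\]
The time integrals of $H_T$ and $B_T$ are invariant under simultaneous rescaling of $t$, $r$ and $T$. For $t>T$ put
\[
\Phi_T(t):=\int_0^\infty\big((b(y)-1)\,e+y\,b(y)\,m\big)\ud r .
\]

\begin{lem}\label{lem:mono}
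For $t>T$ we have $\Phi_T'\le-H_T+C_0B_T$, where $C_0$ depends only on $b$. Moreover, $\Phi_T(t)\to0$ as $t\to\infty$.
\end{lem}

\begin{proof}
By \eqref{eq:en} and \eqref{eq:mom},
\begin{multline*}
\p_t\big((b-1)e+ybm\big)-\p_r\big((b-1)m+yb\sigma\big)\\
=-\frac1\tau\Big(yb'(e+\sigma)+\big(b'+y(b+yb')\big)m+b\,r\psi_t^2\Big)
=-\frac r\tau(\psi_t+y\psi_r)\big((b+yb')\psi_t+b'\psi_r\big).
\end{multline*}
The nonlinearity has dropped out, because $e+\sigma=r(\psi_t^2+\psi_r^2)$. Note that $\psi_t+y\psi_r=S_T\psi/\tau$. For $y\le\frac12$ we have $b+yb'=(1-y^2)^{-3/2}$ and $b'=y(1-y^2)^{-3/2}$, so the right side equals
\[
-(1-y^2)^{-3/2}\,\tau^{-3}\,r(S_T\psi)^2 .
\]
For $\frac12\le y\le1$ it is $O(\tau^{-2}r|S_T\psi||\nabla\psi|)$, and for $y\ge1$ it vanishes. Integrating in $r$ with the help of Remark~\ref{rem:flux} proves the inequality.

Next, $|b-1|+|yb|\lesssim\min(y,1)$. Fix $\delta\in(0,1)$. For large $t$, Lemmas~\ref{lem:ext} and~\ref{lem:inward} with $R=t$ give
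\[
|\Phi_T(t)|\lesssim\delta+\|\bs u(t)\|_{\E(\delta t,2t)}^2+\|\bs u(t)\|_{\E(2t,\infty)}^2\lesssim\delta+C_\delta A(t)^2+X(t).
\]
Let $t\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{lem}\label{lem:absorb}
Let $\eta>0$. For all sufficiently large $L$ and all $T\in[-L,0]$,
\begin{align}
\int_{T+L}^{T+2L}B_T\ud t&\le\eta\Big(\int_{T+L}^{T+2L}H_T\ud t+A(L)^2\Big),\label{eq:abs1}\\
\|\bs u(0)\|_{\E(L,2L)}^2&\le\eta\Big(\int_0^LH_{-L}\ud t+\int_{-L}^0H_L\ud t+A(L)^2\Big).\label{eq:abs2}
\end{align}
\end{lem}

\begin{proof}
Suppose that \eqref{eq:abs1} fails for $L_n\to\infty$ and $T_n\in[-L_n,0]$. We may assume that $T_n/L_n\to T$, and that $\phi_n=\psi_{L_n}/A(L_n)\to\phi$ as in Lemma~\ref{lem:blowdown}. Rescale by $L_n$ and divide by $A(L_n)^2$. The left side then only involves $\phi_n$ on a fixed compact subset of $\R\times(0,\infty)$. So it converges to the number
\[
\beta:=\int_{T+1}^{T+2}\frac1{\tau^2}\int_{\tau/2}^\tau|S_T\phi|\,|\nabla\phi|\,r\ud r\ud t<\infty .
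\]
Since \eqref{eq:abs1} fails, $\beta\ge\eta$, and the normalized integrals of $H_{T_n}$ are bounded. By Fatou's lemma,
\[
\int_{T+1}^{T+2}\int_0^{1/2}(S_T\phi)^2\,r\ud r\ud t<\infty .
\]
Lemma~\ref{lem:blowdown} gives $S_T\phi\equiv0$. Hence $\beta=0$, a contradiction.

If \eqref{eq:abs2} fails for $L_n\to\infty$, the same reasoning gives a limit $\phi$ with $S_{-1}\phi\equiv S_1\phi\equiv0$ and
\[
\int_1^2\big(r|\nabla\phi|^2+k^2\phi^2/r\big)(0,r)\ud r\ge\eta .
\]
The two identities force $\nabla\phi\equiv0$, and then $\phi\equiv0$ by \eqref{eq:lin}. This is again a contradiction.
\end{proof}

\subsection{Proof of the rigidity theorem}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let
\[
\cD(R):=\int_0^\infty H_{-R}\ud t+\int_{-\infty}^0H_R\ud t .
\]

\textbf{Step 1.} We show that for all large $R$,
\begin{equation}\label{eq:key}
\cD(R)+X(R)\le C_1R^{-2}Y(R).
\end{equation}
Take $T=-R$, and divide $[0,\infty)$ into the intervals $[T+L,T+2L]$ with $L=2^jR$, $j\ge0$. On each of them we integrate the inequality of Lemma~\ref{lem:mono} and apply \eqref{eq:abs1} with $C_0\eta=\frac1{32}$. We sum over $j$, using \eqref{eq:sumA} and $\Phi_{-R}(t)\to0$. The result is
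\[
\frac12\int_0^\infty H_{-R}\ud t\le\Phi_{-R}(0)+\frac18X(R).
\]
The same argument applies to the non-radiative solution $u(-t)$. Under time reversal, $e(0,\cdot)$ and $X$ are unchanged, $m(0,\cdot)$ changes sign, and $H_{-R}(t)$ becomes $H_R(-t)$. Adding the two inequalities, we get
\[
\frac12\cD(R)\le2\int_0^\infty\big(b(r/R)-1\big)e(0,r)\ud r+\frac14X(R).
\]
For $r\le R$ we have $|b(r/R)-1|\lesssim r^2/R^2$. For $r\ge R$ we have $b(r/R)-1=-1$ and $e\ge\eb/4$. So the right side is at most $CR^{-2}Y(R)-\frac14X(R)$, which proves \eqref{eq:key}.

\textbf{Step 2.} Let $\eta>0$. By \eqref{eq:abs2}, \eqref{eq:sumA} and \eqref{eq:key}, for all large $R$,
\[
Y(2R)-Y(R)\le4R^2\|\bs u(0)\|_{\E(R,2R)}^2\le4\eta R^2\big(\cD(R)+X(R)\big)\le4C_1\eta\,Y(R).
\]
Choosing $\eta$ small, we obtain $Y(2R)\le\sqrt2\,Y(R)$ for all large $R$. Hence $Y(R)\lesssim R^{1/2}$ for $R\ge1$, and \eqref{eq:key} gives $R\,\cD(R)\to0$ as $R\to\infty$.

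\textbf{Step 3.} Written out,
\[
R\,\cD(R)=\int_\R\int_0^{(R+|t|)/2}\frac R{R+|t|}\Big(\psi_t+\frac{r\operatorname{sgn}t}{R+|t|}\psi_r\Big)^2r\ud r\ud t .
\]
As $R\to\infty$, the integrand converges pointwise to $r\psi_t^2$. By Fatou's lemma, $\psi_t\equiv0$, and Lemma~\ref{lem:static} finishes the proof.
\end{proof}

\begin{cor}\label{cor:rigid}
Let $u$ be an off-axis solution on an open interval $I$ with $G_+=G_-=0$. Assume that $u(t,r)\to0$ for each $r>0$ as $t$ tends to a finite endpoint of $I$. Then $u$ is $0$ or $\pm W_\lam$, and $u=0$ if $I\ne\R$.
\end{cor}

\begin{proof}
By \eqref{eq:char}, $v_t\mp v_r=\K_\pm f$. So $v$ is $C^1$ up to the finite endpoints of $I$, and $|\nabla v|\lesssim r^{-1/2}$. At such an endpoint $v=0$, hence $v_r=0$. One of the functions $\K_\pm f$ also vanishes there, because its ray lies outside $I$. Thus $v_t=0$ there as well. The extension of $u$ by zero to $t\in\R$ is therefore a $C^1$ off-axis solution. It is non-radiative by Remark~\ref{rem:equiv}, and Theorem~\ref{thm:rigid} applies.
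\end{proof}

\section{Decomposition of the solution}\label{sec:decomp}

From now on $\bs u$ is as in Theorem~\ref{thm:main}. It is an off-axis solution on $I=[0,T_+)$, and $G_\pm$ are given by Lemma~\ref{lem:char}. Set $T_*:=0$ in the global case and $T_*:=T_+$ in the blow-up case, so that $\ell(t)=|t-T_*|$.

In the blow-up case, fix a sequence $t_n'\to T_+$ along which $\bs u(t'_n)$ converges weakly in $\E$, and call the limit $\bs u(T_*)$. The estimate \eqref{eq:holder} remains valid at $t=T_*$. In both cases, \eqref{eq:sob} shows that $\psi(T_*,r)\to0$ as $r\to0$ and as $r\to\infty$.

\subsection{Limits of rescalings}

\begin{lem}\label{lem:limits}
Let $t_n\to T_+$ and $\lam_n>0$, and set $\psi_n(t,r):=\psi(t_n+\lam_nt,\lam_nr)$.
\begin{enumerate}
\item If $\lam_n\ll\ell(t_n)$, then a subsequence of $\psi_n$ converges locally uniformly on $\R\times(0,\infty)$, either to $0$ or to $\pm Q(r/\lam)$ for some $\lam>0$.
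\item If $\lam_n=\ell(t_n)$, then $\psi_n\to0$ locally uniformly on $I_\infty\times(0,\infty)$. Here $I_\infty=(-1,\infty)$ in the global case and $I_\infty=(-\infty,1)$ in the blow-up case.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1) put $I_\infty:=\R$. In both cases the time intervals on which the $\psi_n$ are defined converge to $I_\infty$. Rescaling preserves the energy norm. So by \eqref{eq:holder}, a subsequence of $\psi_n$ converges locally uniformly on $I_\infty\times(0,\infty)$ to some $\psi_\infty$. Let $f_n$ and $f_\infty$ be the corresponding sources in \eqref{eq:v}, extended by zero. Formula \eqref{eq:char} becomes
\[
(\p_t\mp\p_r)v_n=\lam_n^{1/2}G_\pm\big(t_n+\lam_n(t\mp r)\big)+\K_\pm f_n .
\]
The functions $\lam_n^{1/2}G_\pm(t_n+\lam_n\,\cdot)$ tend weakly to $0$ in $L^2(\R)$, because $t_n+|\log\lam_n|\to\infty$. Since $|f_n|\lesssim r^{-3/2}$, dominated convergence gives $\K_\pm f_n\to\K_\pm f_\infty$ pointwise and locally boundedly. Hence
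\[
(\p_t\mp\p_r)v_\infty=\K_\pm f_\infty .
\]
It follows that $v_\infty$ is $C^1$ and solves \eqref{eq:v}. By weak lower semicontinuity, $\bs u_\infty(t)$ is bounded in $\E$. So $u_\infty$ is an off-axis solution on $I_\infty$ whose functions $G_\pm$ vanish.

In case (2), at the finite endpoint of $I_\infty$ the function $\psi_n$ equals $\psi(T_*,\ell(t_n)r)$, which tends to $0$. By \eqref{eq:holder}, $\psi_\infty$ tends to $0$ at that endpoint. Corollary~\ref{cor:rigid} now identifies $\psi_\infty$ in both cases. In case (2) every subsequential limit is $0$, so the whole sequence converges.
\end{proof}

\subsection{Identification of the radiation}

In the blow-up case let $\bs u^*(t):=\bs u_0^*:=\bs u(T_*)$. In the global case let $\bs u^*$ be the free wave given by Lemma~\ref{lem:free} with $G=G_+$. In both cases put
\[
\bs w(t):=\bs u(t)-\bs u^*(t).
\]

\begin{prop}\label{prop:rad}
For every $\alpha\in(0,1)$,
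\begin{equation}\label{eq:rad}
\lim_{t\to T_+}\Big(\|\bs w(t)\|_{\E(\alpha\ell(t),\infty)}+\|\bs u^*(t)\|_{\E(0,\alpha\ell(t))}\Big)=0 .
\end{equation}
Moreover, $E(\bs w(t))$ has a finite limit as $t\to T_+$.
\end{prop}

\begin{proof}
Write $\ell=\ell(t)$ and fix $L\ge2$. The second term of \eqref{eq:rad} tends to $0$. In the blow-up case this is because $\ell\to0$. In the global case it follows from Lemma~\ref{lem:free}, which also gives $\|\bs u^*(t)\|_{\E(2t,\infty)}\to0$.

\textbf{Step 1.} (The region $\alpha\ell\le r\le L\ell$.) In case (2) of Lemma~\ref{lem:limits}, the functions $\psi_n(0,\cdot)$ and $\K_\pm f_n(0,\cdot)$ tend to $0$ pointwise and boundedly on $[\alpha,L]$. Scaling back and using \eqref{eq:char}, we get
\[
\lim_{t\to T_+}\int_{\alpha\ell}^{L\ell}\Big(\frac{v^2}{r^2}+\sum_\pm|v_t\mp v_r-G_\pm(t\mp r)|^2\Big)\ud r=0 .
\]
In the blow-up case, the $L^2(\alpha\ell,L\ell)$ norms of $G_\pm(t\mp\cdot)$ tend to $0$, and so does $\|\bs u_0^*\|_{\E(0,L\ell)}$. In the global case, $G_-(t+\cdot)\to0$ in $L^2(0,\infty)$, and $G_+(t-\cdot)$ is matched by the free wave. In both cases $\|\bs w(t)\|_{\E(\alpha\ell,L\ell)}\to0$.

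\textbf{Step 2.} (The region $r\ge L\ell$.) Let $t'\in I$ with $|t'-t|\le\ell$. Then $\|v(t)-v(t')\|_{L^2(0,\infty)}\lesssim\ell$. By \eqref{eq:char}, for almost all $r\ge L\ell$,
\[
\big|(v_t\mp v_r)(t,r)-(v_t\mp v_r)\big(t',r\pm(t'-t)\big)\big|\lesssim\ell\,r^{-3/2}.
\]
With all norms taken in $L^2(L\ell,\infty)$, these two bounds give
\[
\Big\|\frac{v(t)-v(t')}r\Big\|+\sum_\pm\Big\|(v_t\mp v_r)(t)-(v_t\mp v_r)\big(t',\cdot\pm(t'-t)\big)\Big\|\lesssim\frac1L .
\]
In the global case take $t'=0$, and use $\|\bs u(0)\|_{\E(t,\infty)}\to0$. In the blow-up case take $t'=t_n'$ and pass to the weak limit, which gives the same inequality with $t'=T_*$. Then use the continuity of translations in $L^2$. In both cases
\[
\limsup_{t\to T_+}\|\bs w(t)\|_{\E(L\ell,\infty)}\lesssim1/L .
\]
Combining this with Step 1 and letting $L\to\infty$ proves \eqref{eq:rad}.

\textbf{Step 3.} (The energy.) Split the integrals of the energy densities at $r=\ell/2$. By \eqref{eq:rad},
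\[
E(\bs w(t))=E(\bs u(t))-E(\bs u^*(t))+o(1).
\]
The first term on the right is constant, and so is the second in the blow-up case. In the global case $\|\bs u^*(t)\|_\E$ is constant, while Lemma~\ref{lem:free} and \eqref{eq:sob} give $\|u^*(t)\|_{L^p}^p\lesssim\int_0^\infty(v^*/r)^2\ud r\to0$.
\end{proof}

\subsection{Bubbling along an arbitrary sequence of times}

Let $\kappa:=\|\bs W\|_\E^2=\|W\|_{L^p}^p$.

\begin{lem}\label{lem:bubbles}
Every sequence $t_n\to T_+$ has a subsequence for which there exist $N\ge0$, signs $\iota_j$ and scales $\lam_{n,1}\ll\dots\ll\lam_{n,N}\ll\ell(t_n)$ such that $\bs g_n:=\bs w(t_n)-\sum_{j=1}^N\iota_j\bs W_{\lam_{n,j}}$ satisfies
\begin{equation}\label{eq:pyth}
\|g_n\|_{L^p}\to0,\qquad\|w(t_n)\|_{L^p}^p\to N\kappa,\qquad\|\bs w(t_n)\|_\E^2=N\kappa+\|\bs g_n\|_\E^2+o(1).
\end{equation}
\end{lem}

\begin{proof}
Put $\omega_n(s):=e^{ks}w(t_n,e^s)$ and $q(s):=Q(e^s)$. We give $H^1(\R)$ the norm $\|\omega\|^2=\int(\omega_s^2+k^2\omega^2)\ud s$. This change of variables is an isometry from radial $\dot H^1$ onto $H^1(\R)$, and from $L^p$ onto $L^p(\R)$. In particular $\omega_n$ is bounded in $H^1(\R)$. Recall that weak convergence in $H^1(\R)$ implies locally uniform convergence.

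Suppose that $\omega_n(\cdot+s_n)$ has a nonzero weak limit along a subsequence. Then $e^{s_n}\ll\ell(t_n)$, by the first term in \eqref{eq:rad}. By the second term, $u^*$ does not contribute to the limit. So Lemma~\ref{lem:limits}(1) shows that the limit is a translate of $\pm q$.

Assume that we have found $J\ge0$ sequences $s_{n,j}$ such that $|s_{n,i}-s_{n,j}|\to\infty$ for $i\ne j$ and $\omega_n(\cdot+s_{n,j})\rightharpoonup\iota_jq$. Let
\[
h_n:=\omega_n-\sum_{j=1}^J\iota_jq(\cdot-s_{n,j}).
\]
Then $h_n(\cdot+s_{n,j})\rightharpoonup0$ for each $j$, and therefore $\|\omega_n\|^2=J\kappa+\|h_n\|^2+o(1)$.

If $\|h_n\|_{L^\infty}\not\to0$, pass to a subsequence and choose $s_n$ with $|h_n(s_n)|\ge c>0$. Necessarily $|s_n-s_{n,j}|\to\infty$ for each $j$. So $\omega_n(\cdot+s_n)$ has a nonzero weak limit along a further subsequence. After adding a constant to $s_n$, this limit is $\pm q$, and we have found one more sequence.

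Since $J\kappa\le\sup_n\|\omega_n\|^2$, the procedure stops at some $J=N$ with $\|h_n\|_{L^\infty}\to0$. Then
\[
\|h_n\|_{L^p(\R)}^p\le\|h_n\|_{L^\infty}^{p-2}\|h_n\|_{L^2(\R)}^2\to0 .
\]
Set $\lam_{n,j}:=e^{s_{n,j}}$ and order these scales, passing to a subsequence once more. The second statement in \eqref{eq:pyth} follows from the first and the separation of the scales.
\end{proof}

\section{Conclusion of the proof}

\subsection{The number of bubbles and the remainder}

\begin{lem}\label{lem:strong}
In Lemma~\ref{lem:bubbles}, the integer $N$ does not depend on the sequence, and $\|\bs g_n\|_\E\to0$.
\end{lem}

\begin{proof}
The function $P(t):=\|w(t)\|_{L^p}^p$ is continuous and bounded, so its limit points as $t\to T_+$ form an interval. By Lemma~\ref{lem:bubbles} they are integer multiples of $\kappa$. Hence $P(t)\to N\kappa$ for a single integer $N$. By Proposition~\ref{prop:rad},
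\[
\gamma(t):=\|\bs w(t)\|_\E^2-P(t)=2E(\bs w(t))-\frac2DP(t)
\]
has a limit $\gamma_*$. By \eqref{eq:pyth}, $\|\bs g_n\|_\E^2\to\gamma_*$. It remains to show that $\gamma_*=0$.

Let $\chi$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Define
\[
\fv(t):=\int_0^\infty\chi\Big(\frac r{\ell(t)}\Big)\,r\psi_t\Big(r\psi_r+\frac12\psi\Big)\ud r .
\]
By \eqref{eq:rad}, $\|\bs u(t)\|_{\E(\alpha\ell,\ell/2)}\to0$ for every $\alpha\in(0,\frac12)$. Since
\[
|\fv(t)|\lesssim\alpha\ell+\ell\,\|\bs u(t)\|_{\E(\alpha\ell,\ell/2)}^2 ,
\]
we have $\fv(t)=o(\ell(t))$. Now add \eqref{eq:mom} to one half of \eqref{eq:lag}, and use Remark~\ref{rem:flux} and $|\ell'|=1$. This gives
\[
\fv'(t)=-\frac12\int_0^\infty\chi\Big(\frac r\ell\Big)\Big(\eb-\frac{|\psi|^p}r\Big)\ud r+O\big(\|\bs u(t)\|_{\E(\ell/4,\ell/2)}^2\big)=-\frac12\gamma(t)+o(1),
\]
where the last equality follows from \eqref{eq:rad}. Integrating over $[t,t+\ell(t)/2]$, we find $\gamma_*\ell(t)=o(\ell(t))$. So $\gamma_*=0$.
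\end{proof}

\subsection{End of the proof: choice of the scales}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r_0:=\sqrt{D(D-2)}$. Since $Q(r_0^2/r)=Q(r)$, we have $\int_0^{r_0}W^pr^{D-1}\ud r=\kappa/2$. The function
\[
M(t,\rho):=\int_0^\rho|w(t,r)|^p\,r^{D-1}\ud r
\]
is continuous in $(t,\rho)$ and nondecreasing in $\rho$, and $M(t,\infty)\to N\kappa$ as $t\to T_+$. For $t$ close to $T_+$ and $1\le j\le N$, define $\lam_j(t)$ as the smallest solution $\lam$ of
\begin{equation}\label{eq:scale}
M(t,r_0\lam)=\big(j-\tfrac12\big)\kappa .
\end{equation}

Take any sequence $t_n\to T_+$, and pass to a subsequence as in Lemma~\ref{lem:bubbles}. For every $x>0$,
\[
M(t_n,x\lam_{n,j})\to(j-1)\kappa+\int_0^xW^pr^{D-1}\ud r .
\]
The limit is strictly increasing in $x$ and equals $(j-\frac12)\kappa$ at $x=r_0$. Therefore
\begin{equation}\label{eq:match}
\lam_j(t_n)/\lam_{n,j}\to1,\qquad\lam_j(t_n)^k\,w\big(t_n,r_0\lam_j(t_n)\big)\to\iota_jW(r_0),
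\end{equation}
where the second limit uses $\|\bs g_n\|_\E\to0$ and \eqref{eq:sob}.

As the sequence was arbitrary, there is $T_0\in(0,T_+)$ such that $w(t,r_0\lam_j(t))\ne0$ for all $t\in[T_0,T_+)$ and all $j$. For such $t$, the function $M(t,\cdot)$ is strictly increasing near $r_0\lam_j(t)$. So the solution of \eqref{eq:scale} is unique and depends continuously on $t$. The sign of $w(t,r_0\lam_j(t))$ is then constant on $[T_0,T_+)$. By \eqref{eq:match}, the signs $\iota_j$ do not depend on the sequence.

By \eqref{eq:match} and Lemma~\ref{lem:strong}, every sequence $t_n\to T_+$ has a subsequence along which the expression in \eqref{eq:main} tends to $0$. This proves \eqref{eq:main}.

Finally, suppose that $T_+<\infty$ and $N=0$. Then $\bs u(t)\to\bs u_0^*$ in $\E$, contradicting Lemma~\ref{lem:cauchy}. So $N\ge1$ in the blow-up case.
\end{proof}

\subsection{Absence of elastic collisions}

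\begin{proof}[Proof of Proposition~\ref{prop:inelastic}]
The solution is bounded in $\E$, so it is an off-axis solution on its lifespan $(T_-,T_+)$. By \eqref{eq:main} with $\bs u^*=0$, we have $\|\bs u(t)\|_{\E(\ell(t)/2,\infty)}\to0$ as $t\to T_+$. Hence $G_+=0$ by \eqref{eq:G}. If $T_+<\infty$, then also $u(t,r)\to0$ for each $r>0$, by \eqref{eq:sob}. The same holds at $T_-$, with $G_-$ in place of $G_+$. Corollary~\ref{cor:rigid} shows that $u$ is stationary.
\end{proof}

\end{document}
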